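\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CP}{\mathbb{C}P^{2}}
\newcommand{\CPb}{\overline{\mathbb{C}P}{}^{2}}
\newcommand{\Yam}{\mathcal{Y}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{The open book theorem fails in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A simply-connected closed manifold of dimension at least five is an open book precisely when its signature vanishes. We show that this is false for smooth $4$-manifolds. Every oriented $4$-dimensional open book, whatever its page and monodromy, is obtained from a manifold with an $\mathcal{F}$-structure by surgeries of codimension at least three. Its Yamabe invariant is therefore nonnegative, and if it is aspherical then its $L^{2}$-Betti numbers vanish. As an application, the only simply-connected symplectic $4$-manifolds that are open books are the two $S^{2}$-bundles over $S^{2}$, and being an open book is not a homeomorphism invariant.
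\end{abstract}

\maketitle

\section{Introduction}

An open book decomposition describes a closed manifold in terms of a manifold of one dimension less and one of its diffeomorphisms. Huang and Theriault~\cite{HT} used this description to decompose loop spaces and to decide rational ellipticity, under conditions on the monodromy. Behind any such use of open books lies the question of which manifolds have them. This paper addresses that question in dimension four, the dimension left open by the classical existence theorems.

Let $V$ be a compact smooth manifold and let $h$ be a diffeomorphism of $V$ which is the identity near $\partial V$. Write $V_{h}$ for the mapping torus of $h$. The \emph{open book} with \emph{page} $V$ and \emph{monodromy} $h$ is the closed manifold
\[
M(V,h)=V_{h}\cup_{\partial V\times S^{1}}(\partial V\times D^{2}).
\]
It depends only on the isotopy class of $h$ relative to $\partial V$. A smooth manifold \emph{is an open book} if it is diffeomorphic to some $M(V,h)$. We allow $V$ to be disconnected and to have closed components, so our results also cover mapping tori.

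An oriented open book is a union of two copies of $V\times I$, so its signature is zero by Novikov additivity. Winkelnkemper~\cite{W} proved the converse for simply-connected manifolds of dimension greater than six. Lawson~\cite{La} and Quinn~\cite{Q} removed the hypothesis on the fundamental group in odd dimensions, and Quinn found a complete algebraic obstruction in even dimensions at least six. In particular, for a simply-connected closed manifold of dimension at least five, being an open book is a property of the homotopy type, equivalent to the vanishing of the signature. The same statement holds in dimension three by Alexander's theorem.

In dimension four, Kastenholz~\cite{Kas} adapted work of Bucher and Neofytidis~\cite{BN} on mapping tori to show that open books have zero simplicial volume. He deduced that Quinn's obstruction is incomplete there. Simplicial volume vanishes for all simply-connected manifolds, however, and for these we know of no earlier obstruction other than the signature. Our first result shows that Winkelnkemper's theorem fails.

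\begin{theorem}\label{mainthm}
Let $M$ be a closed simply-connected smooth $4$-manifold.
\begin{itemize}
\item[(a)] If $M$ is an open book and $b^{+}(M)\geq 2$, then all the Seiberg--Witten invariants of $M$ vanish.
\item[(b)] If $M$ is symplectic, then it is an open book if and only if it is diffeomorphic to $S^{2}\times S^{2}$ or to $\CP\#\CPb$.
\end{itemize}
\end{theorem}

Both manifolds in part~(b) are rationally elliptic, so in dimension four a simply-connected, rationally hyperbolic open book is never symplectic. On the other hand, there are many simply-connected symplectic $4$-manifolds of signature zero, starting with the algebraic surfaces of Moishezon and Teicher~\cite{MT}. Using the examples of Baykur and Hamada~\cite{BH} we obtain the following.

\begin{corollary}\label{exoticcor}
Let $N$ be $\#_{n}(\CP\#\CPb)$ with $n\geq 9$ odd, or $\#_{n}(S^{2}\times S^{2})$ with $n\geq 11$ odd. Then $N$ is an open book, but there is a smooth manifold homeomorphic to $N$ which is not an open book.
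\end{corollary}

These results come from a structure theorem which places no condition on the page, the monodromy or the fundamental group. Recall that an \emph{$\mathcal{F}$-structure}, introduced by Cheeger and Gromov~\cite{CG}, is a compatible system of local torus actions. As in~\cite{PP}, the actions may have fixed points.

\begin{theorem}\label{structurethm}
Every oriented $4$-dimensional open book is obtained from a closed, possibly disconnected, $4$-manifold with an $\mathcal{F}$-structure by finitely many surgeries on embedded spheres of dimensions $0$ and $1$.
\end{theorem}

Recall that the \emph{Yamabe invariant} $\Yam(M)$ of a closed connected $4$-manifold is the supremum over conformal classes of the infimum of $\int_{M}s\,d\mu$, where $s$ is the scalar curvature of a unit volume metric in the class.

\begin{theorem}\label{yamabethm}
Let $M$ be a connected oriented $4$-dimensional open book. Then $\Yam(M)\geq 0$. Consequently:
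\begin{itemize}
\item[(a)] $M$ is not diffeomorphic to a complex surface of general type;
\item[(b)] if $b^{+}(M)\geq 2$ and $\chi(M)>0$, then all the Seiberg--Witten invariants of $M$ vanish.
\end{itemize}
\end{theorem}

The same structure also restricts the homotopy type. Recall that an open set $U\subset M$ is \emph{amenable} if the image of $\pi_{1}(U,x)\to\pi_{1}(M,x)$ is amenable for every $x\in U$. The \emph{multiplicity} of a cover is the largest number of its members having a common point.

\begin{theorem}\label{amenablethm}
Let $M$ be a connected oriented $4$-dimensional open book. Then $M$ has a cover by amenable open sets of multiplicity at most four. Consequently its simplicial volume is zero, and if $M$ is aspherical then all its $L^{2}$-Betti numbers vanish and $\chi(M)=0$.
\end{theorem}

The statement about simplicial volume is Kastenholz's theorem. The idea of following the prime and torus decompositions of the page is taken from~\cite{BN,Kas}. Those papers estimate a homotopy invariant, whereas we need to control the smooth structure. The key point is that the passage from the prime summands of the page to the page itself is realized by a $5$-dimensional cobordism with handles of index at most two. Combining surgery with collapse to bound the Yamabe invariant follows the pattern of~\cite{Pe,PP}. We do not classify $4$-dimensional open books, and our obstructions say nothing about homotopy $4$-spheres.

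The paper is organized as follows. Section~\ref{sec:elem} introduces a class of $4$-manifolds, called elementary, which have $\mathcal{F}$-structures and amenable covers. Section~\ref{sec:reduction} reduces an arbitrary page, up to surgery, to irreducible pages with incompressible boundary. Section~\ref{sec:irreducible} shows that open books with such pages are elementary. The theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:examples} proves Corollary~\ref{exoticcor} and gives examples showing the limits of the obstructions. The results we use from $3$-manifold topology are stated in Appendix~\ref{appendix}.

\section{Local circle actions and elementary manifolds}
\label{sec:elem}

From now on all manifolds are smooth, pages are oriented and $3$-dimensional, and monodromies preserve orientation.

A \emph{local circle action} on a compact manifold $X$ consists of a double cover $\widetilde{X}\to X$, possibly trivial, and a circle action on $\widetilde{X}$ which is effective on each component and is inverted by the deck transformation. Together these give an action of $O(2)$ on $\widetilde{X}$. The generating vector field descends to a field $\pm\xi$ on $X$, defined up to sign, and the orbits descend to a partition of $X$ into points and embedded circles. The boundary has an invariant collar, so the restriction to $\partial X$ is again a local circle action.

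An effective circle action on $X$ gives a local one by using the trivial cover. A local circle action is \emph{nonsingular} if $\xi$ has no zeros. In that case $\widetilde{X}$ is the cover given by the two orientations of the orbits, so the action is determined by $\pm\xi$. On an oriented $3$-manifold the orbits of a nonsingular local circle action form a Seifert fibration, and every Seifert fibration arises in this way.

\begin{lemma}\label{orbitlemma}
Two nonsingular local circle actions on a compact manifold $X$ with the same orbits are conjugate by a diffeomorphism isotopic to the identity.
\end{lemma}

\begin{proof}
The two actions have the same double cover, on which their generators are $\xi$ and $f\xi$ for a positive function $f$ on $X$. For $0\leq u\leq 1$ put
\[
\xi_{u}=(1-u+u/f)^{-1}\xi.
\]
An orbit which is principal for both actions is traversed by $\xi_{u}$ in time $(1-u)+u=1$. Such orbits are dense, so $\xi_{u}$ generates a circle action. We obtain a smooth path of $O(2)$-actions on $\widetilde{X}$. By the rigidity of compact group actions~\cite{PS}, this path is induced by an isotopy of $\widetilde{X}$. The deck transformation is the same for all $u$, so the isotopy commutes with it and descends to $X$.
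\end{proof}

\begin{lemma}\label{toruslemma}
Let $g$ be a diffeomorphism of a compact connected oriented $3$-manifold $P$. Suppose that $g$ is isotopic either to a diffeomorphism of finite order or to one which permutes the fibres of a Seifert fibration. Then $P_{g}$ has a nonsingular local circle action.
\end{lemma}

\begin{proof}
The diffeomorphism type of $P_{g}$ depends only on the isotopy class of $g$, where isotopies may move the boundary. If $g$ has finite order then the suspension flow is periodic, and a rescaling of it is the required action.

In the second case, choose a local circle action $\pm\xi$ whose orbits are the Seifert fibres. Then $\pm g_{\ast}\xi$ has the same orbits. By Lemma~\ref{orbitlemma} we may isotope $g$ so that it preserves $\pm\xi$. This field then descends from $P\times I$ to $P_{g}$.
\end{proof}

\begin{definition}\label{elemdef}
A closed oriented $4$-manifold is \emph{elementary} if each of its components $N$ satisfies one of the following conditions.
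\begin{itemize}
\item[(E1)] $N$ fibres over a circle or a closed surface, the fibre is a closed flat manifold, and the structure group consists of affine maps.
\item[(E2)] There is a closed two-sided hypersurface $Y\subset N$, possibly empty or disconnected, and a flat metric on $Y$, such that the manifold obtained by cutting $N$ along $Y$ has a local circle action whose generator is parallel on both copies of $Y$.
\end{itemize}
\end{definition}

For example, $S^{4}$ is elementary, with $Y$ empty. The next lemma shows that the matching condition in~(E2) can be arranged automatically.

\begin{lemma}\label{gluinglemma}
Let $N$ be a closed oriented $4$-manifold and let $Z\subset N$ be a closed two-sided hypersurface with aspherical components. Suppose that the manifold obtained by cutting $N$ along $Z$ has a local circle action which is nonsingular on the boundary. Then $N$ is elementary.
\end{lemma}

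\begin{proof}
Each component $Z_{0}$ of $Z$ receives a nonsingular local circle action from each side. In particular it is an aspherical Seifert manifold. Changing the gluing along $Z_{0}$ by an isotopy does not change the diffeomorphism type of $N$.

If $Z_{0}$ is not flat then the two Seifert fibrations are isotopic, by Theorem~\ref{mcgthm}(d). By Lemma~\ref{orbitlemma} we may assume that the two actions agree. Using invariant collars, they then fit together to give a local circle action across $Z_{0}$.

If $Z_{0}$ is flat, fix a flat metric on it. By Theorem~\ref{mcgthm}(c) and Lemma~\ref{orbitlemma}, each of the two actions is conjugate, by a diffeomorphism isotopic to the identity, to one with a parallel generator. Thus (E2) holds with $Y$ the union of the flat components of $Z$.
\end{proof}

We recall the definition of an $\mathcal{F}$-structure used in~\cite[Section 5]{PP}. It consists of a finite open cover $\{U_{i}\}$, finite Galois covers $\widetilde{U}_{i}\to U_{i}$, and actions with finite kernel of positive dimensional tori on the $\widetilde{U}_{i}$, normalized by the deck groups. Each intersection of the $U_{i}$ is required to be invariant under the actions involved, and these actions must lift to commuting actions on the fibre product of the covers.

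\begin{proposition}\label{elemprop}
An elementary manifold has an $\mathcal{F}$-structure, and it has a cover by amenable open sets of multiplicity at most four.
\end{proposition}

\begin{proof}
Let $N$ be a component. Suppose first that (E1) holds, with fibre $F$. Let $T\to F$ be the torus cover corresponding to the translation subgroup of $\pi_{1}(F)$. This subgroup is characteristic. Choose a finite cover of the base by open balls $B_{i}$ with contractible nonempty intersections. Over $B_{i}$ take the cover $T\times B_{i}$ with its action by translations. Over an intersection $B$ of the balls, the fibre product of the covers is a disjoint union of copies of $T\times B$. Since the transition maps are affine, all the actions lift to actions by translations, and these commute. This is an $\mathcal{F}$-structure. The base also has a cover by open balls of multiplicity at most three. Their preimages have virtually abelian fundamental groups, and so are amenable.

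Now suppose that (E2) holds. Choose a bicollar $Y\times[-1,1]$ on whose two halves the local action is the product extension of parallel fields $\pm\xi_{-}$ and $\pm\xi_{+}$ on $Y$. Put
\[
U_{0}=N\setminus\big(Y\times[-\tfrac{1}{2},\tfrac{1}{2}]\big),\qquad
U_{-}=Y\times(-1,\tfrac{1}{4}),\qquad
U_{+}=Y\times(-\tfrac{1}{4},1).
\]
Give $U_{0}$ the original local action, and give $U_{-}$ and $U_{+}$ the product actions generated by $\xi_{-}$ and $\xi_{+}$. The intersections are invariant. On each of them the two generators are either equal or both parallel along $Y$, so they commute. After precomposing with the squaring map of the circle, the actions lift to the fibre products of the double covers. This is an $\mathcal{F}$-structure.

For the amenable cover, let $q\colon N\to Q$ be the quotient map which collapses each component of $Y$, and each orbit in $N\setminus Y$, to a point. The orbit space of the cut manifold is a compact polyhedron of dimension three. The space $Q$ is obtained from it by collapsing disjoint subpolyhedra to points, so $Q$ is a compact polyhedron of dimension at most three. Each fibre of $q$ is a point, a circle or a flat $3$-manifold, and so has an amenable tubular neighbourhood. As $q$ is a closed map, every point of $Q$ has an open neighbourhood whose preimage lies in such a tubular neighbourhood. Refine this cover of $Q$ to one of multiplicity at most four and take preimages.
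\end{proof}

\section{A reduction to irreducible pages}
\label{sec:reduction}

For closed $4$-manifolds, write $N\rightsquigarrow M$ if $M$ is obtained from the disjoint union of $N$ and finitely many copies of $S^{4}$ by finitely many surgeries on spheres of dimensions $0$ and $1$. This relation is transitive. In this section we use it to remove first the essential spheres and then the compressing discs from a page.

A \emph{sphere system} in $V$ is a finite union $\Sigma$ of disjoint $2$-spheres in the interior of $V$. Let $V|\Sigma$ be the result of cutting along $\Sigma$ and capping the new boundary spheres with balls. Call $\Sigma$ \emph{complete} if every component of $V|\Sigma$ is irreducible. Complete systems exist by the prime decomposition theorem.

For a complete system, form a $4$-manifold $W(\Sigma)$ as follows. Attach a $3$-handle to $V\times I$ along each sphere of $\Sigma\times\{1\}$, and then attach a $4$-handle along each component of $V|\Sigma$ which is a $3$-sphere. The boundary of $W(\Sigma)$ consists of $V=V\times\{0\}$, the \emph{side} $\partial V\times I$, and the union $V^{\flat}$ of the remaining components of $V|\Sigma$. Every diffeomorphism of $S^{2}$ or $S^{3}$ is isotopic to an isometry~\cite{Sm,Ce}, so $W(\Sigma)$ does not depend on the choice of attaching maps. For the same reason, $h\times\id$ extends to a diffeomorphism $W(\Sigma)\to W(h(\Sigma))$.

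The following lemma is of a familiar kind. When $V$ is a connected sum of copies of $S^{1}\times S^{2}$ it is the theorem of Laudenbach and Po\'{e}naru~\cite{LP}. We include a proof in the form we need.

\begin{lemma}\label{extensionlemma}
Let $\Sigma$ be a complete sphere system in $V$. Every monodromy $h$ of $V$ extends to a diffeomorphism $H$ of $W(\Sigma)$ which is the identity on the side.
\end{lemma}

\begin{proof}
Call two complete systems $\Sigma$ and $\Sigma'$ \emph{equivalent} if there is a diffeomorphism $W(\Sigma)\to W(\Sigma')$ which is the identity on $V$ and on the side. It suffices to show that any two complete systems are equivalent, since we may then compose $W(\Sigma)\to W(h(\Sigma))$ with an equivalence $W(h(\Sigma))\to W(\Sigma)$. Isotopic systems are equivalent.

Suppose that $\Sigma$ is complete and $S$ is a sphere disjoint from it. Then $S$ bounds a ball in $V|\Sigma$, so cutting along $S$ only adds a $3$-sphere component. Thus $\Sigma\cup S$ is complete. The $3$-handle attached along $S$ is cancelled by the $4$-handle attached along the new component, and the cancellation takes place away from $V$ and the side. Hence $\Sigma\cup S$ is equivalent to $\Sigma$. In particular, two disjoint complete systems are both equivalent to their union.

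In general, make $\Sigma$ and $\Sigma'$ transverse and induct on the number of circles in $\Sigma\cap\Sigma'$. Choose an innermost disc $D\subset\Sigma'$, so that $D\cap\Sigma=\partial D$ lies on a sphere $S$ of $\Sigma$. Compress $S$ along $D$ and push the two resulting spheres $S_{1}$ and $S_{2}$ slightly off $S$, to the side of $D$. Then $S$, $S_{1}$ and $S_{2}$ bound a three-holed $3$-sphere $R$ whose interior misses $\Sigma$. Put
\[
\Sigma_{1}=\Sigma\cup S_{1}\cup S_{2},\qquad \Sigma_{2}=\Sigma_{1}\setminus S.
\]
The manifold $V|\Sigma_{2}$ is obtained from $V|\Sigma_{1}$ by taking the connected sum of the $3$-sphere coming from $R$ with another component. Therefore $\Sigma_{2}$ is complete. By the previous paragraph, $\Sigma$, $\Sigma_{1}$ and $\Sigma_{2}$ are equivalent. Since $\Sigma_{2}$ meets $\Sigma'$ in fewer circles than $\Sigma$ does, the induction is complete.
\end{proof}

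The diffeomorphism $H$ restricts to an orientation preserving diffeomorphism $h^{\flat}$ of $V^{\flat}$ which is the identity on the boundary. It may permute the closed components.

\begin{proposition}\label{sphereprop}
There is a relation $M(V^{\flat},h^{\flat})\rightsquigarrow M(V,h)$.
\end{proposition}

\begin{proof}
Write $W=W(\Sigma)$. The boundary of the mapping torus $W_{H}$ contains $\partial V\times I\times S^{1}$. Filling this in gives a $5$-dimensional cobordism
\[
E=W_{H}\cup(\partial V\times I\times D^{2})
\]
from $M(V^{\flat},h^{\flat})$ to $M(V,h)$.

Let $C$ be a thin collar of $V^{\flat}\cup(\partial V\times I)$ in $W$. After an isotopy, $H$ preserves $C$ and is a product on it. Then $C_{H}\cup(\partial V\times I\times D^{2})$ is a collar of $M(V^{\flat},h^{\flat})$ in $E$. Turning the handles of $W$ upside down shows that $W$ is built from $C$ by attaching handles of index $0$ and $1$.

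Write the base circle of $W_{H}$ as a union of two arcs $J$ and $J'$, and trivialize the bundle over each. Over $J$, a handle $e$ of $W$ of index $i$ contributes a handle $e\times J$ of index $i$. Over $J'$, it contributes a handle $e\times J'$ which is also attached along $e\times\partial J'$, and so has index $i+1$. Thus $E$ is built from the collar by attaching handles of index at most two. A $0$-handle adds a copy of $S^{4}$ to the outgoing boundary, while handles of index $1$ and $2$ perform surgeries on spheres of dimensions $0$ and $1$.
\end{proof}

We next deal with compressing discs. In what follows, the boundary of a ball and the empty boundary both count as incompressible.

\begin{lemma}\label{disclemma}
Suppose that every component of $V$ is irreducible. Then there is a page $V'$, with monodromy $h'$, whose components are irreducible with incompressible boundary, such that $M(V',h')\rightsquigarrow M(V,h)$.
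\end{lemma}

\begin{proof}
Let $D$ be a compressing disc for $\partial V$. The discs $D$ and $h(D)$ agree near their boundary. By irreducibility and the usual innermost circle argument, they are isotopic relative to the boundary. Using also that diffeomorphisms of a disc relative to its boundary are isotopic to the identity~\cite{Sm}, we may isotope $h$ relative to $\partial V$ so that it is the identity near a product neighbourhood $D\times I$ of $D$.

Let $V_{1}$ be the closure of $V\setminus(D\times I)$ and let $h_{1}$ be the restriction of $h$. The components of $V_{1}$ are irreducible. The part of $M(V,h)$ lying over $D\times I$ is
\[
(D\times I\times S^{1})\cup(\partial D\times I\times D^{2})\cong S^{3}\times I,
\]
and $M(V_{1},h_{1})$ is obtained by replacing it with the two $4$-balls $D\times\partial I\times D^{2}$. Thus $M(V,h)$ is obtained from $M(V_{1},h_{1})$ by surgery on a $0$-sphere. Each compression lowers the sum of the squares of the genera of the boundary components, so the process terminates.
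\end{proof}

\section{Open books with irreducible pages}
\label{sec:irreducible}

The monodromy is the identity on the boundary of the page. We first show that this forces it to be trivial on a hyperbolic piece of infinite volume.

\begin{lemma}\label{genuslemma}
Let $P$ be a compact connected oriented $3$-manifold which is irreducible and atoroidal, has incompressible boundary, and has a boundary component of genus at least two. Let $g$ be a diffeomorphism of $P$ which is the identity near every boundary component of genus at least two. Then $g$ is isotopic to the identity.
\end{lemma}

\begin{proof}
The manifold $P$ is not Seifert fibred. By Theorem~\ref{jsjthm}, the complement of its boundary tori is $(\mathbb{H}^{3}\cup\Omega)/\Gamma$ for a geometrically finite Kleinian group $\Gamma$, with $\Omega\neq\emptyset$. Choose a lift $\widetilde{g}$ of $g$ which is the identity on one component of $\Omega$. It induces an automorphism $g_{\ast}$ of $\Gamma=\pi_{1}(P)$.

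Since $g$ is the identity on $\Omega/\Gamma$, the map $\widetilde{g}$ agrees on each component of $\Omega$ with an element of $\Gamma$. Hence it is conformal on $\Omega$. By Theorem~\ref{mardenthm}, its restriction to $\Omega$ extends to a M\"{o}bius transformation. This transformation fixes an open set and so is the identity. Therefore $g_{\ast}=\id$. As $P$ is aspherical, $g$ is homotopic to the identity, and Theorem~\ref{mcgthm}(a) completes the proof.
\end{proof}

\begin{proposition}\label{irreducibleprop}
If every component of $V$ is irreducible with incompressible boundary, then $M(V,h)$ is elementary.
\end{proposition}

\begin{proof}
A component with nonempty boundary is preserved by $h$. An orbit of closed components contributes the mapping torus of a first return map. We may therefore assume that $V$ is connected.

We begin with three special cases. If $V$ is a ball then $h$ is isotopic to the identity relative to the boundary~\cite{Ce}, so $M(V,h)\cong S^{4}$. If $V$ is closed and flat then $h$ is isotopic to an affine map by Theorem~\ref{mcgthm}(c), so (E1) holds. If $V$ is a torus bundle with Anosov gluing map, then $h$ may be assumed to permute the torus fibres by Theorem~\ref{mcgthm}(e). Then $V_{h}$ is a torus bundle over a surface. Its structure group reduces to the affine group~\cite{EE}, so (E1) holds again.

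In all other cases, let $\mathcal{T}$ be the minimal family of tori in Theorem~\ref{jsjthm}. By its uniqueness, we may isotope $h$ relative to $\partial V$ so that it preserves a closed product neighbourhood $\nu(\mathcal{T})$. Call the components of $\nu(\mathcal{T})$, and the components of the closure of its complement, \emph{blocks}. The monodromy permutes the blocks. Hence $V_{h}$ is a union of mapping tori $P_{g}$, one for each orbit, where $P$ is a block in the orbit and $g$ is its first return map. We claim that $g$ always satisfies the hypothesis of Lemma~\ref{toruslemma}. There are four cases.

\emph{Case 1: $P$ has a boundary component of genus at least two.} Then $P$ is not Seifert fibred, so it is atoroidal. All its boundary components of genus at least two lie in $\partial V$, so $g$ is the restriction of $h$ and is the identity near them. By Lemma~\ref{genuslemma}, $g$ is isotopic to the identity.

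\emph{Case 2: $P$ is not Seifert fibred and its boundary is a possibly empty union of tori.} Then $P$ is hyperbolic of finite volume, and $g$ is isotopic to a map of finite order by Theorem~\ref{mcgthm}(b).

\emph{Case 3: $P$ is Seifert fibred and is not $T^{2}\times I$.} If $P$ is spherical then Theorem~\ref{mcgthm}(b) applies. Otherwise $P$ is aspherical and is not a closed flat manifold. By Theorem~\ref{mcgthm}(d), $g$ is isotopic to a map which permutes the fibres of a Seifert fibration.

\emph{Case 4: $P\cong T^{2}\times[-1,1]$.} By Theorem~\ref{mcgthm}(e), $g$ is isotopic to a map $(x,u)\mapsto(Ax,\pm u)$ with $A\in GL_{2}(\mathbb{Z})$. If $P=V$ then $A$ is the identity. Otherwise, the minimality of $\mathcal{T}$ and the exclusion of Anosov torus bundles imply that $P$ is a component of $\nu(\mathcal{T})$ and that it is adjacent to a block covered by Cases 1--3. Some power of $h$ preserves that block and the common boundary torus. On that block it is isotopic to a map which has finite order or permutes Seifert fibres. It follows that a positive power of $A$ fixes a nonzero class in $H_{1}(T^{2})$, so the eigenvalues of $A$ are roots of unity. Thus either $A$ has finite order, or it has an integral eigenvector with eigenvalue $\pm1$. In the latter case it permutes the fibres of a linear circle fibration of $T^{2}$. This proves the claim.

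By Lemma~\ref{toruslemma}, every $P_{g}$ has a nonsingular local circle action. The remaining part of $M(V,h)$ is $\partial V\times D^{2}$. Rotation of the disc gives it a circle action which is nonsingular on the boundary. These pieces meet along torus bundles over the circle and along products $F\times S^{1}$, where $F$ is a component of $\partial V$. Since $V$ is irreducible and is not a ball, $F$ is not a sphere. So all these hypersurfaces are aspherical, and Lemma~\ref{gluinglemma} shows that $M(V,h)$ is elementary.
\end{proof}

\section{The proofs of the main theorems}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{structurethm}]
Let $M$ be an oriented $4$-dimensional open book. By Proposition~\ref{sphereprop}, Lemma~\ref{disclemma} and Proposition~\ref{irreducibleprop}, there is an elementary manifold $N$ with $N\rightsquigarrow M$. Adding copies of $S^{4}$ to $N$ keeps it elementary. Hence
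\begin{equation}\label{surgeryeq}
\begin{minipage}{0.8\textwidth}
$M$ is obtained from an elementary manifold by finitely many surgeries on spheres of dimensions $0$ and $1$.
\end{minipage}
\end{equation}
An elementary manifold has an $\mathcal{F}$-structure by Proposition~\ref{elemprop}.
\end{proof}

For Theorem~\ref{yamabethm} we use three known results about closed connected $4$-manifolds.
\begin{itemize}
\item[(Y1)] A manifold with an $\mathcal{F}$-structure has $\Yam\geq0$. This is due to Paternain and Petean~\cite[Theorem B and Section 7]{PP}.
\item[(Y2)] The condition $\Yam\geq0$ is preserved by connected sums and by surgeries of codimension at least three. This is due to Kobayashi~\cite{Ko} for connected sums. For surgeries it is due to Gromov and Lawson~\cite{GL} when $\Yam>0$, and to Petean and Yun~\cite{PY} when $\Yam=0$.
\item[(Y3)] Suppose that $M$ has a spin$^{c}$ structure with $c_{1}^{2}>0$ for which the Seiberg--Witten equations have a solution for every metric. Then $\Yam(M)<0$. Moreover, $\Yam(M)<0$ for every complex surface of general type. These results are due to LeBrun~\cite{Le1,Le2}. The first follows from the estimate $\int s^{2}\,d\mu\geq32\pi^{2}c_{1}^{2}$.
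\end{itemize}

\begin{proof}[Proof of Theorem~\ref{yamabethm}]
By (Y1), every component of the manifold with an $\mathcal{F}$-structure in Theorem~\ref{structurethm} has $\Yam\geq0$. The surgeries have codimension four or three, so by (Y2) this remains true of every component after each surgery. Hence $\Yam(M)\geq0$. Part~(a) now follows from (Y3).

For part~(b), suppose that some spin$^{c}$ structure has a nonzero Seiberg--Witten invariant. As $b^{+}(M)\geq2$, its equations have a solution for every metric. The expected dimension of the moduli space is nonnegative and the signature $\sigma(M)$ is zero, so
\[
c_{1}^{2}\geq2\chi(M)+3\sigma(M)=2\chi(M)>0.
\]
Then (Y3) gives $\Yam(M)<0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
A closed simply-connected $4$-manifold has $\chi\geq2$, so part~(a) follows from Theorem~\ref{yamabethm}(b).

For part~(b), suppose that $M$ is an open book with a symplectic form $\omega$ and canonical class $K$. Then $\sigma(M)=0$ and $K^{2}=2\chi(M)>0$. If $b^{+}(M)\geq2$ then the canonical spin$^{c}$ structure has Seiberg--Witten invariant $\pm1$ by Taubes' theorem~\cite{Ta}, contradicting part~(a). So $b^{+}(M)=1$ and $b_{2}(M)=2$.

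Two classes of positive square cannot be orthogonal when $b^{+}=1$, so $K\cdot[\omega]\neq0$. For the same reason, the self-dual part of $K$ is nonzero for every metric. Hence the invariant of the canonical spin$^{c}$ structure defined with small perturbations is independent of the metric. If $K\cdot[\omega]>0$, small perturbations lie in the chamber in which Taubes' theorem gives the value $\pm1$. The equations then have a solution for every metric, and (Y3) contradicts Theorem~\ref{yamabethm}. Therefore $K\cdot[\omega]<0$. By a theorem of Liu~\cite{Li}, a closed symplectic $4$-manifold with $K\cdot[\omega]<0$ is rational or ruled. As $M$ is simply-connected and $b_{2}(M)=2$, it is diffeomorphic to $S^{2}\times S^{2}$ or $\CP\#\CPb$.

Conversely, both of these manifolds are open books, as shown in Example~\ref{standardex}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{amenablethm}]
By~(\ref{surgeryeq}) and Proposition~\ref{elemprop}, it suffices to show that the existence of an amenable open cover of multiplicity at most four is preserved by surgery on a sphere $\gamma$ of dimension $0$ or $1$.

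Let $\{U_{i}\}$ be such a cover of $M_{0}$, which we may take to be finite, and let $M_{1}$ be the result of the surgery. As $\gamma$ has dimension at most one, there are open sets $U_{i}'\subset U_{i}$ which cover $\gamma$ and have multiplicity at most two. Choose a closed tubular neighbourhood $B$ of $\gamma$ inside their union, and put
\[
U_{i}''=(U_{i}\setminus B)\cup U_{i}'.
\]
The sets $U_{i}''\subset U_{i}$ form an amenable open cover of $M_{0}$ of multiplicity at most four, and each point of $B$ lies in at most two of them.

Perform the surgery by replacing a smaller closed tubular neighbourhood $B'$ of $\gamma$. Let $U\subset M_{1}$ be the open set obtained from the interior of $B$. It has the homotopy type of $S^{3}$ or $S^{2}$, and so is simply-connected. The sets $U_{i}''\setminus B'$ together with $U$ cover $M_{1}$ with multiplicity at most four. Since $\gamma$ has codimension at least three, removing $B'$ does not change the fundamental group of any component of $M_{0}$. Therefore $U_{i}''\setminus B'$ is amenable in $M_{0}\setminus B'$, and hence in $M_{1}$.

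This proves the first assertion. By Gromov's vanishing theorem~\cite{Gr}, a closed oriented $n$-manifold with an amenable open cover of multiplicity at most $n$ has zero simplicial volume. By a theorem of Sauer~\cite{Sa}, if such a manifold is aspherical then all its $L^{2}$-Betti numbers vanish. Their alternating sum is the Euler characteristic.
\end{proof}

\section{Examples and the limits of the obstructions}
\label{sec:examples}

We first recall why the obstruction in Theorem~\ref{mainthm} cannot be seen by the homotopy type.

\begin{example}\label{standardex}
Let $V=S^{2}\times I$, and let $h(x,u)=(\rho_{u}x,u)$ for a based loop $\rho$ in $SO(3)$ which is constant near the ends. Projection to $I$ makes $M(V,h)$ an $S^{2}$-bundle over $M(I,\id)=S^{2}$ with clutching function $\rho$. Hence $S^{2}\times S^{2}$ and $\CP\#\CPb$ are open books.

The calculation in Lemma~\ref{disclemma} shows that a boundary connected sum of pages gives the connected sum of the open books. So $\#_{n}(S^{2}\times S^{2})$ and $\#_{n}(\CP\#\CPb)$ are open books for all $n\geq0$. These realize all unimodular forms of signature zero. By Freedman's theorem~\cite{Fr}, every closed simply-connected smooth $4$-manifold of signature zero is therefore homeomorphic to an open book. By Wall's theorem~\cite{Wall}, it becomes diffeomorphic to one after taking the connected sum with enough copies of $S^{2}\times S^{2}$.
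\end{example}

\begin{proof}[Proof of Corollary~\ref{exoticcor}]
The manifold $N$ is an open book by Example~\ref{standardex}. For each $N$ in the statement, Baykur and Hamada~\cite{BH} construct a symplectic manifold homeomorphic to $N$. It is not an open book, by Theorem~\ref{mainthm}(b).
\end{proof}

The Yamabe invariant also obstructs open books in cases where the Euler characteristic is zero, so that Theorem~\ref{yamabethm}(b) does not apply.

\begin{example}
Let $X$ be a symplectic manifold homeomorphic to $\#_{11}(S^{2}\times S^{2})$, and let $M=X\#\big(\#_{12}(S^{1}\times S^{3})\big)$. Then $M$ is spin with $\chi(M)=\sigma(M)=0$, so it is parallelizable. Its fundamental group is free, so its simplicial volume is zero. Since $S^{1}\times S^{3}=M(S^{1}\times D^{2},\id)$, it is homeomorphic to an open book.

Surgery on twelve circles turns $M$ into $X$, and $\Yam(X)<0$ by Taubes' theorem and (Y3). Thus $\Yam(M)<0$ by (Y2), and $M$ is not an open book.
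\end{example}

We finish by showing that the hypotheses and conclusions above cannot simply be strengthened.

\begin{example}
The product of an open book decomposition of $T^{3}$ with a circle is an open book decomposition of $T^{4}$ with nonempty binding. The torus has $\Yam(T^{4})=0$, so the inequality in Theorem~\ref{yamabethm} is sharp. It is symplectic with $b^{+}=3$, so it has a nonzero Seiberg--Witten invariant. Hence the condition $\chi(M)>0$ cannot be dropped from Theorem~\ref{yamabethm}(b), and simple connectivity cannot be dropped from Theorem~\ref{mainthm}. It also shows that the aspherical case of Theorem~\ref{amenablethm} is not vacuous.
\end{example}

\appendix
\section{Results from three-manifold topology}
\label{appendix}

For readers coming from homotopy theory, we state the results on $3$-manifolds used above. Throughout, $P$ is a compact connected oriented irreducible $3$-manifold with incompressible, possibly empty, boundary, and $P$ is not a ball. It is \emph{atoroidal} if every incompressible torus in it is parallel to the boundary. Isotopies of diffeomorphisms in this appendix may move the boundary.

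The first statement combines the torus decomposition of Jaco--Shalen and Johannson, in the form given in~\cite[Theorem 1.9]{Ha}, with the geometrization theorems of Thurston and Perelman. See~\cite{Kap,MoT} for the latter.

\begin{theorem}\label{jsjthm}
There is a finite family $\mathcal{T}$ of disjoint incompressible tori in the interior of $P$ such that each component of $P$ cut along $\mathcal{T}$ is Seifert fibred or atoroidal. A minimal such family is unique up to isotopy.

If a component is not Seifert fibred, then the complement of its boundary tori is diffeomorphic to $(\mathbb{H}^{3}\cup\Omega)/\Gamma$, where $\Gamma$ is a torsion free geometrically finite Kleinian group with domain of discontinuity $\Omega$. If $\Omega$ is empty then $\Gamma$ has finite covolume.\qed
\end{theorem}

\begin{theorem}\label{mcgthm}
Let $g$ be an orientation preserving diffeomorphism of $P$.
\begin{itemize}
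\item[(a)] If $P$ is aspherical and $g$ is homotopic to the identity, then $g$ is isotopic to the identity.
\item[(b)] If $P$ is spherical, or hyperbolic of finite volume, then $g$ is isotopic to a diffeomorphism of finite order.
\item[(c)] Suppose that $P$ is closed and has a flat metric. Then $g$ is isotopic to an affine map, and every Seifert fibration of $P$ is isotopic to one whose fibres are parallel geodesics.
\item[(d)] Suppose that $P$ is aspherical and Seifert fibred, and is neither $T^{2}\times I$ nor a closed flat manifold. Then $g$ is isotopic to a map which permutes the fibres of a Seifert fibration. If $P$ is closed, its Seifert fibration is unique up to isotopy.
\item[(e)] If $P=T^{2}\times[-1,1]$, then $g$ is isotopic to a map $(x,u)\mapsto(Ax,\pm u)$ with $A\in GL_{2}(\mathbb{Z})$. If $P$ is a torus bundle with Anosov gluing map, then $g$ is isotopic to a map which permutes the torus fibres.\qed
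\end{itemize}
\end{theorem}

Part~(a) is due to Waldhausen~\cite[Theorem 7.1]{Wald} for Haken manifolds, to Scott~\cite{Sc2} and Boileau--Otal~\cite{BO} for the remaining Seifert manifolds, and to Gabai--Meyerhoff--Thurston~\cite{GMT} for closed hyperbolic manifolds.

In part~(b), $g$ is isotopic to an isometry. This is~\cite{Mc} in the spherical case, and follows from Mostow--Prasad rigidity and part~(a) in the hyperbolic case. Every component of a compact Lie group contains an element of finite order, which gives the statement.

For part~(c), every Seifert fibration of $P$ is by parallel geodesics for some flat metric~\cite{Sc1}. By Bieberbach's theorem and part~(a), any two flat metrics on $P$ are related by an affine diffeomorphism isotopic to the identity.

For part~(d), see~\cite[Chapter VI]{Ja} and~\cite{Sc1,Sc2,BO}. The fibration is unique up to isotopy except on the twisted $I$-bundle over the Klein bottle. That manifold has two fibrations up to isotopy, and no diffeomorphism exchanges them since their bases are different.

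Part~(e) follows from part~(a), since the automorphism induced by $g$ on the fundamental group is realized by a map of the stated form.

The last statement is a case of Marden's isomorphism theorem~\cite[Theorem 8.1]{Ma}.

\begin{theorem}\label{mardenthm}
Let $\Gamma$ be a torsion free, nonelementary, geometrically finite Kleinian group with nonempty domain of discontinuity $\Omega$. A conformal homeomorphism of $\Omega$ which induces an automorphism of $\Gamma$ is the restriction of a M\"{o}bius transformation.\qed
\end{theorem}

\end{document}
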